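\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theor}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cI}{c_{\mathcal I}}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title[Norms that survive every renorming]{Krivine's theorem beyond $\ell^p$: norms that survive every renorming.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Krivine's theorem, $\ell^p$ is finitely represented in every Banach space isomorphic to it. We prove that an arbitrary norm can be made indestructible in this sense at no cost in type or cotype. Namely, if $E$ has type $p$ and cotype $q$, where $p<q$, then there is a reflexive space $X$ of type $p$ and cotype $q$ such that $E$ is finitely represented in every space isomorphic to $X$. Thus Rademacher type and cotype admit no local renorming theorem like that of Enflo and Pisier. In particular, for each $n$ there is a space of type $2-\varepsilon$ and cotype $2+\varepsilon$ for all $\varepsilon>0$, every renorming of which contains all $n$-dimensional normed spaces almost isometrically. We also characterize the spaces that are finitely represented in all renormings of some $p$-convex and $q$-concave symmetric sequence space.
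\end{abstract}

\maketitle

\section{Introduction.}

Some of the basic results of the local theory of Banach spaces draw an almost isometric conclusion from an isomorphic hypothesis. Recall that a Banach space $E$ is {\it finitely represented} in a Banach space $X$ if, for each $\varepsilon>0$, each finite-dimensional subspace of $E$ is $(1+\varepsilon)$-isomorphic to a subspace of $X$. By Dvoretzky's theorem \cite{Dv}, $\ell^2$ is finitely represented in any infinite-dimensional space. The next statement is a consequence of Krivine's theorem \cite{Kr} (see also \cite{Ro}). For $\ell^1$, and also for $c_0$, it goes back to James \cite{Ja}.

\begin{theor}\label{Krivine}
If $1\le p<\infty$, then $\ell^p$ is finitely represented in every Banach space isomorphic to $\ell^p$.
\end{theor}

It is convenient to give this phenomenon a name.

\begin{defin}
A Banach space $X$ {\it forces} a Banach space $E$ if $E$ is finitely represented in every Banach space isomorphic to $X$.
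\end{defin}

Much is known about the spaces $\ell^p$ forced by a given space. By the Maurey--Pisier theorem \cite{MP}, an infinite-dimensional space $X$ forces $\ell^{p_X}$ and $\ell^{q_X}$, where $p_X$ is the supremum of its types and $q_X$ is the infimum of its cotypes. For separable symmetric sequence spaces, Astashkin \cite{As} proved that crude and almost isometric representability of $\ell^p$ by disjoint equimeasurable sequences are equivalent. For spaces of fundamental type he also found all such $p$ in terms of the Boyd indices. These results lead to the question studied here: {\it which norms, apart from those of $\ell^p$, can be forced?}

A space without finite cotype forces every Banach space, so the geometry of $X$ has to be restricted. The known renorming theorems then impose restrictions on $E$.

\begin{theor}\label{renorm}
{\rm (a) (Enflo \cite{En}, Pisier \cite{Pi})} Every superreflexive space has an equivalent uniformly convex norm whose modulus of convexity is of power type.

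{\rm (b) (Figiel and Johnson \cite{FJ}; see \cite[Proposition 1.d.8]{LT2})} Every $p$-convex and $q$-concave Banach lattice has an equivalent lattice norm whose $p$-convexity and $q$-concavity constants equal $1$.
\end{theor}

For Rademacher type and cotype the picture has been far less complete. Every non-reflexive space forces $\ell^1_2$ \cite{Ja}, and even every two-dimensional space (V.~Kadets \cite{Ka}). Davis, Johnson and Lindenstrauss \cite{DJL} showed that $X$ forces $\ell^1_{k+1}$ if the $k$-th iterate of the operation $X\mapsto X^{**}/X$ gives a nonzero space. Farahat \cite{Fa} constructed such spaces of nontrivial type, and Pisier and Xu \cite{PX} reached type $2$; see \cite{LS} for recent progress on this problem. All the norms just listed embed isometrically into $L^1$. We do not know of any earlier example of a space of finite cotype that forces $\ell^\infty_3$.

Our first main result (Theorem \ref{main}) shows that type and cotype impose no restrictions besides the obvious ones. {\it If $p<q$, then every space of type $p$ and cotype $q$ is forced by a reflexive space of type $p$ and cotype $q$} (Corollary \ref{cor type}). The remaining case $p=q=2$ is a true exception. In fact, for a prescribed $r\in(1,\infty)$, a single space forcing $E$ inherits from $E$ all linear inequalities that bound a vector-valued $\ell^q$-norm by a vector-valued $\ell^p$-norm with $p<r<q$. It follows that Theorem \ref{renorm} has no counterpart for type and cotype. If a local isometric property can be achieved by renorming in all spaces of type $p$ and cotype $q$, then all these spaces have it already (Corollary \ref{cor no}).

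The proof proceeds as follows. We glue many copies of a finite-dimensional space along the edges of a layered graph. A blocking argument in the spirit of \cite{Ja} shows that every equivalent norm reproduces a given subspace of $E$ on one of the copies. The main difficulty is to equip the glued space with a norm of the right type and cotype. On forests we do this by real interpolation, developing the method that Pisier and Xu \cite{PX} used for sequences of bounded variation. We then transfer the estimates to graphs of large girth.

In the last section we turn to lattices and symmetric spaces. Our second main result (Theorem \ref{sym}) says that there the restriction coming from Theorem \ref{renorm}(b) is the only one. For $1\le p\le q<\infty$ we construct a $p$-convex and $q$-concave symmetric sequence space that forces every lattice with $p$-convexity and $q$-concavity constants $1$, including itself. For $p=q$ this is Theorem \ref{Krivine}, which is not used in the proof.

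\section{Preliminaries.}

All spaces are real and nonzero. We write $u'$ for the exponent conjugate to $u$, and $d(\cdot,\cdot)$ for the Banach--Mazur distance.

\subsection{Linear inequalities, type and cotype.}\label{prel1}

Let $1\le p\le q<\infty$. A {\it $(p,q)$-inequality} $\mathcal I$ is given by two finite real matrices $(a_{ij})$ and $(b_{ij})$ with the same number of columns. For vectors $x_j$ of a Banach space $X$ put
\begin{equation}\label{xieta}
\xi_i=\sum_j a_{ij}x_j,\qquad \eta_i=\sum_j b_{ij}x_j .
\end{equation}
We denote by $\cI(X)\in[0,\infty]$ the least constant $c$ such that
$$
\Big(\sum_i\|\eta_i\|^q\Big)^{1/q}\le c\Big(\sum_i\|\xi_i\|^p\Big)^{1/p}\qquad\text{for all }x_j\in X.
$$
Cotype $q<\infty$ means that a certain family of $(1,q)$-inequalities holds with a common constant. By Kahane's inequality, type $p$ is expressed in the same way by a family of $(p,u)$-inequalities, for any fixed $u\in[p,\infty)$; see \cite[\S\,1.e]{LT2}. Every space has cotype $\infty$.

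Clearly $\cI(\R)\le\cI(X)$ and $\cI(X)\le d(X,Y)\cI(Y)$. If $p\le u\le q$, two applications of Minkowski's inequality give
\begin{equation}\label{sums}
\cI\Big(\Big(\bigoplus_k X_k\Big)_{\ell^u}\Big)=\sup_k\cI(X_k),\qquad \cI(L^u)=\cI(\R).
\end{equation}
Since $\ell^2$ embeds isometrically into $L^p$, we have $\cI(H)=\cI(\R)$ for every Hilbert space $H$.

\subsection{Banach lattices and symmetric sequence spaces.}

For $1\le p\le q<\infty$ let $\cL(p,q)$ be the class of Banach lattices with $p$-convexity and $q$-concavity constants $1$. This means that all finite families satisfy
$$
\Big\|\Big(\sum|x_j|^p\Big)^{1/p}\Big\|\le\Big(\sum\|x_j\|^p\Big)^{1/p},\quad
\Big(\sum\|x_j\|^q\Big)^{1/q}\le\Big\|\Big(\sum|x_j|^q\Big)^{1/q}\Big\|.
$$
A lattice is $p$-convex and $q$-concave if these inequalities hold up to constant factors. A $q$-concave lattice is order continuous, so each of its finite-dimensional subspaces embeds almost isometrically into finite-dimensional sublattices (see \cite[Chapter 1]{LT2}).

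A {\it separable symmetric sequence space} is the completion of the space $c_{00}$ of finitely supported sequences in a lattice norm that is invariant under permutations. The norm in Theorem \ref{renorm}(b) is defined by formulas involving only the original norm and the lattice operations. Hence it is symmetric if the original norm is.

\subsection{Networks of normed spaces.}\label{prel3}

A {\it network} $\Gamma$ is a finite simple graph with the following data. To each node $g$ there corresponds a finite-dimensional normed space $F_g$. To each ordered pair $(g,h)$ of adjacent nodes there correspond $v_{gh}\in F_g$ and $\psi_{gh}\in F_g^*$ with
$$
\|v_{gh}\|=\|\psi_{gh}\|=\psi_{gh}(v_{gh})=1 .
$$
The network is {\it separated} if
\begin{equation}\label{sep}
|\psi_{gh}(v_{gk})\,\psi_{gk}(v_{gh})|\le 1/2
\end{equation}
whenever $h$ and $k$ are distinct neighbours of $g$. Let $V=V(\Gamma)$ be the quotient of $\bigoplus_gF_g$ by the relations $v_{gh}=v_{hg}$. For an edge $e=\{g,h\}$ we denote the common image of these two vectors by $v_e$.

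By a {\it walk} we always mean a non-backtracking walk, possibly of length $0$. For a walk $\gamma=(g_0,\dots,g_l)$ let $t_\gamma\colon F_{g_0}\to F_{g_l}$ be the composition of the contractions
$$
F_{g_{i-1}}\ni y\mapsto \psi_{g_{i-1}g_i}(y)\,v_{g_ig_{i-1}}\in F_{g_i},\qquad i=1,\dots,l .
$$
We say that $\Gamma$ has {\it range $L$} if $t_\gamma=0$ for all walks of length greater than $L$. We shall deal only with forests and with networks that have range $L$ and girth greater than $2L$. In both cases, for any nodes $h$ and $g$, at most one walk $\gamma$ from $h$ to $g$ has $t_\gamma\ne0$.

For $y\in F_h$ put $\pi_gy=\sum_\gamma t_\gamma y$, the sum being over the walks from $h$ to $g$. Thus $\pi_g$ is a contraction on each $F_h$ and is the identity on $F_g$. For an edge $e=\{h,k\}$ we have
$$
\pi_gv_{hk}=\sum_{\gamma:\,h\to g}t_\gamma v_{hk}+\sum_{\gamma:\,k\to g}t_\gamma v_{kh},
$$
where both sums are restricted to walks that do not start with $e$. The right-hand side is symmetric in $h$ and $k$. Therefore $\pi_g$ is a well-defined map $V\to F_g$, and we may regard $F_g$ as a subspace of $V$. For a set $S$ of nodes we write $V_S=\sum_{g\in S}F_g$.

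For $x\in V$ define
$$
[x]_1=\inf\Big\{\sum_g\|x_g\|:\ x=\sum_gx_g,\ x_g\in F_g\Big\},\qquad [x]_\infty=\max_g\|\pi_gx\| .
$$
Then $[x]_\infty\le[x]_1$. For $1<r<\infty$ we use the real interpolation seminorm
$$
[x]_r=\Big(\int_0^\infty\Big(\frac{K(t,x)}t\Big)^rdt\Big)^{1/r},\qquad K(t,x)=\inf_{x=a+b}\big([a]_1+t[b]_\infty\big).
$$
If $x\in F_g$, then $K(t,x)=\min(1,t)\|x\|$, and so
\begin{equation}\label{node}
[x]_r=(r')^{1/r}\|x\|,\qquad x\in F_g .
\end{equation}

We also need these quantities for finite families $x=(x_i)$ of elements of $V$. Linear maps act on families termwise, and $x\in V_S$ means that all $x_i$ lie in $V_S$. For a family $y$ in $F_g$ and $1\le u<\infty$ put $\|y\|_u=(\sum_i\|y_i\|^u)^{1/u}$. Replacing the norm of $F_g$ by $\|\cdot\|_u$ in the above definitions, we obtain $[x]_{1,u}$, $[x]_{\infty,u}$, $K_u(t,x)$ and $[x]_{r,u}$.

\section{Forcing an arbitrary Banach space without loss of type and cotype.}

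Here is the first main result.

\begin{theor}\label{main}
Let $E$ be a Banach space and let $1<r<\infty$. There is an $\ell^r$-sum $X$ of a sequence of finite-dimensional spaces with the following properties:

{\rm (a)} $E$ is finitely represented in every Banach space isomorphic to $X$;

{\rm (b)} whenever $1\le p<r<q<\infty$, there is a constant $M$ such that $\cI(X)\le M\cI(E)$ for all $(p,q)$-inequalities $\mathcal I$.
\end{theor}

We deduce it from a finite-dimensional statement, whose proof occupies Sections \ref{forests} and \ref{girth}.

\begin{prop}\label{finite}
Let $G$ be a finite-dimensional normed space, let $k\ge2$ be an integer and let $1\le s<r<\infty$. There is a finite-dimensional normed space $W$ such that:

{\rm (a)} for every $\Lambda\ge1$ and every norm $N$ on $W$ with $\|x\|_W\le N(x)\le\Lambda\|x\|_W$, there is a linear map $A\colon G\to W$ satisfying
$$
\big|N(Aa)-\|a\|\big|\le\frac{700\Lambda}{k}\|a\|,\qquad a\in G;
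$$

{\rm (b)} if $1\le p\le s$ and $r<q<\infty$, then $\cI(W)\le M_0\cI(G)$ for all $(p,q)$-inequalities $\mathcal I$, where $M_0$ depends only on $p$, $q$ and $r$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
The Banach--Mazur compacta are separable. Hence there are finite-dimensional subspaces $G_k$, $k\ge2$, of $E$ such that $\liminf_kd(G,G_k)=1$ for every finite-dimensional $G\subset E$. Take $s_k\in[1,r)$ with $s_k\to r$. Let $W_k$ be given by Proposition \ref{finite} for $G_k$, $k$ and $s_k$, and put $X=(\bigoplus_kW_k)_{\ell^r}$.

After scaling, an equivalent norm on $X$ satisfies the hypothesis of Proposition \ref{finite}(a) on every $W_k$ with the same $\Lambda$. This gives (a).

Now fix $p<r<q$. For all but finitely many $k$ we have $s_k\ge p$, and so $\cI(W_k)\le M_0\cI(E)$. For the remaining $k$, comparison with a Euclidean space gives
$$
\cI(W_k)\le(\dim W_k)^{1/2}\cI(\R)\le(\dim W_k)^{1/2}\cI(E).
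$$
Thus (b) follows from \eqref{sums}.
\end{proof}

\begin{cor}\label{cor type}
Let $1\le p\le2\le q\le\infty$ and $p<q$. For a Banach space $E$ the following conditions are equivalent:

{\rm (i)} $E$ has type $p$ and cotype $q$;

{\rm (ii)} $E$ is forced by a separable reflexive space of type $p$ and cotype $q$.

Moreover, every Banach space $E$ is forced by a separable reflexive space $X$ with $p_X=p_E$ and $q_X=q_E$.
\end{cor}

\begin{proof}
Type and cotype pass to finitely represented spaces, so (ii) implies (i). For the converse, apply Theorem \ref{main} with $r\in(p,q)$ and use the description of type and cotype in Section \ref{prel1}. For the last assertion take $r=2$.
\end{proof}

\begin{cor}\label{cor no}
Let $p$ and $q$ be as in Corollary \ref{cor type}. Let $\mathcal P$ be a class of Banach spaces that contains every space finitely represented in one of its members. If every reflexive space of type $p$ and cotype $q$ is isomorphic to a member of $\mathcal P$, then every space of type $p$ and cotype $q$ belongs to $\mathcal P$.
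\end{cor}

\begin{proof}
Given $E$, take $X$ from Corollary \ref{cor type}(ii) and renorm it into $\mathcal P$. Then $E$ is finitely represented in a member of $\mathcal P$.
\end{proof}

\begin{cor}
For every $n$ there is a separable reflexive space $X$ with $p_X=q_X=2$ that forces all $n$-dimensional normed spaces. Given $0<\varepsilon<1$, one may require instead that $X$ have type $2$ and cotype $2+\varepsilon$, or type $2-\varepsilon$ and cotype $2$.
\end{cor}

\begin{proof}
Let $E$ be the $\ell^2$-sum of a dense sequence in the $n$-dimensional Banach--Mazur compactum. By John's theorem, $E$ is isomorphic to $\ell^2$. Now apply Corollary \ref{cor type}.
\end{proof}

\begin{remark}
The case $p=q=2$ must be excluded from Corollary \ref{cor type}. Indeed, by Kwapie\'n's theorem \cite{Kw}, a space of type $2$ and cotype $2$ forces only Hilbert spaces, and so it does not force $\ell^1_2$. Similarly, Theorem \ref{main}(b) fails for $p=q=r$. For $E=\ell^1_2$ it would give $X$ martingale type $r$ (if $r\le2$) or martingale cotype $r$ (if $r\ge2$), and hence an equivalent uniformly convex norm \cite{Pi}.
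\end{remark}

\section{Linear inequalities in spaces built on forests.}\label{forests}

In this section $T$ is a separated network whose graph is a forest, $V=V(T)$, and $1\le p<r<q<\infty$. The constants implied by $\lesssim$ and $\asymp$ depend only on $p$, $q$ and $r$. Our goal is the following estimate.

\begin{prop}\label{forest}
For every $(p,q)$-inequality $\mathcal I$,
$$
\cI\big(V,[\cdot]_r\big)\lesssim\max_g\cI(F_g).
$$
\end{prop}

We begin with some algebra. For an edge $e=\{g,h\}$ put
$$
\psi_e(x)=\psi_{gh}(\pi_gx)=\psi_{hg}(\pi_hx).
$$
The two expressions agree on each $F_k$, by the definition of $\pi_g$ and $\pi_h$. The same definition shows that if the path from $k$ to a node $g$ contains an edge $e$, then
\begin{equation}\label{markov}
\pi_gx=\psi_e(x)\,\pi_gv_e,\qquad x\in F_k .
\end{equation}
In particular, $\pi_gx=\psi_e(x)v_e$ if $e$ is the last edge of this path. Consequently, the identity
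$$
x=\sum_g\pi_gx-\sum_e\psi_e(x)v_e
$$
holds on each $F_k$, and hence on $V$. So the maps $\pi_g$ separate the points of $V$, and all the seminorms of Section \ref{prel3} are norms.

Let $S$ be a set of nodes. For a connected component $C$ of $T\setminus S$, let $\partial C$ be the set of edges joining $C$ to $S$. We call $S$ {\it admissible} if $|\partial C|\le2$ for all such $C$.

\begin{lemma}\label{cut}
{\rm (a)} Every set of at most $k$ nodes is contained in an admissible set of at most $2k$ nodes.

{\rm (b)} Let $w$ be a nonnegative weight on the nodes and let $k\ge1$. There is an admissible set $S$ with $|S|\le2k$ such that $w(C)\le w(T)/k$ for each component $C$ of $T\setminus S$.
\end{lemma}

\begin{proof}
Choose a root in each tree of $T$.

(a) Add to the given set the nearest common ancestors of all its pairs of nodes lying in one tree. This at most doubles the set, and the resulting set $S$ is closed under taking such ancestors. At most one edge leads from a component $C$ towards the root. If two edges led from $C$ away from the root, the nearest common ancestor of their ends in $S$ would lie in $C$, which is impossible.

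(b) Consider the nodes whose subtree of descendants, including the node itself, has weight greater than $w(T)/k$. Mark one that is farthest from its root, delete its subtree, and repeat in the remaining forest with the same threshold. Fewer than $k$ nodes get marked, and all components of the complement of the marked set have weight at most $w(T)/k$. It remains to apply (a).
\end{proof}

\begin{lemma}\label{proj}
Let $S$ be admissible. There is a linear operator $R_S$ on $V$ such that, for all $1\le u<\infty$ and all families $x$ and $y$:

{\rm (a)} $x-R_Sx\in V_S$, and $\pi_gR_Sx=0$ for $g\in S$;

{\rm (b)} if $g$ lies in a component $C$ of $T\setminus S$ and $y\in V_{T\setminus C}$, then
$$
\|\pi_gR_Sx\|_u\le9[x-y]_{\infty,u};
$$

{\rm (c)} if $y\in V_S$, then $[y]_{1,u}\le11|S|\,[y]_{\infty,u}$.
\end{lemma}

\begin{proof}
Fix a component $C$ and consider the matrix $(\psi_e(v_f))_{e,f\in\partial C}$. Its diagonal entries equal $1$, and all its entries have modulus at most $1$. Suppose that $\partial C=\{e,f\}$ with $e\ne f$, and let $(g_0,\dots,g_{l+1})$, $l\ge1$, be the path with first edge $e$ and last edge $f$. By \eqref{sep},
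$$
|\psi_f(v_e)\psi_e(v_f)|=\prod_{i=1}^l\big|\psi_{g_ig_{i+1}}(v_{g_ig_{i-1}})\,\psi_{g_ig_{i-1}}(v_{g_ig_{i+1}})\big|\le\frac12 .
$$
Thus the matrix is invertible, and the entries of its inverse have modulus at most $2$. Let $Q_Cx$ be the unique linear combination of the vectors $v_e$, $e\in\partial C$, for which $\psi_e(Q_Cx)=\psi_e(x)$ for all $e\in\partial C$. (If $\partial C=\emptyset$, then $Q_C=0$.) For a family $x$, each of the at most two families of coefficients has $\ell^u$-norm at most $4[x]_{\infty,u}$. Hence
\begin{equation}\label{Q}
[Q_Cx]_{\infty,u}\le[Q_Cx]_{1,u}\le8[x]_{\infty,u}.
\end{equation}

Let $x\in F_k$ with $k\notin C$. If the path from $k$ to $C$ enters $C$ through the edge $e$, then \eqref{markov} holds for all $g\in C$. Every edge of $\partial C$ has an end in $C$, so
\begin{equation}\label{Qout}
Q_Cx=\psi_e(x)v_e .
\end{equation}
If $k$ and $C$ lie in different trees, then $Q_Cx=0$ and $\pi_gx=0$ for $g\in C$. It follows that
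\begin{equation}\label{outside}
\pi_g(x-Q_Cx)=0\qquad\text{for }g\in C,\ x\in V_{T\setminus C}.
\end{equation}
On the other hand, if $x\in V_C$, then $x-Q_Cx$ belongs to $V_C$ and is annihilated by all $\psi_e$, $e\in\partial C$. By \eqref{markov}, $\pi_g(x-Q_Cx)=0$ for $g\notin C$.

Now write $x\in V$ as $x=x_S+\sum_Cx_C$ with $x_S\in V_S$ and $x_C\in V_C$, and put
$$
R_Sx=\sum_C(x_C-Q_Cx_C).
$$
By the preceding paragraph, $\pi_gR_Sx=0$ for $g\in S$, and $\pi_gR_Sx=\pi_g(x-Q_Cx)$ for $g\in C$. Hence $R_Sx$ does not depend on the decomposition, and $R_S$ is linear. Since $Q_C$ takes values in $V_S$, we get (a). Assertion (b) follows from \eqref{outside} and \eqref{Q}.

To prove (c), call a {\it link} either an edge with both ends in $S$ or a component $C$ with $|\partial C|=2$. The links are the edges of a forest on $S$, so there are at most $|S|$ of them. We claim that for $y\in V_S$
$$
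y=\sum_{g\in S}\pi_gy-\sum_{e\subset S}\psi_e(y)v_e-\sum_{C:\,|\partial C|=2}\Big(\sum_{e\in\partial C}\psi_e(y)v_e-Q_Cy\Big).
$$
It suffices to check this for $y\in F_k$, $k\in S$. The terms coming from trees that do not contain $k$ vanish. In the tree of $k$, match each $g\in S\setminus\{k\}$ with the last link on the path from $k$ to $g$. This is a bijection onto the links of that tree. If $f$ is the last edge of the path, then $\pi_gy=\psi_f(y)v_f$. The term of the matched link equals $\psi_f(y)v_f$ too; for a component this follows from \eqref{Qout}. Only $\pi_ky=y$ remains, which proves the claim. Together with \eqref{Q}, it gives (c).
\end{proof}

Next, we describe the interpolation norm by means of best approximation. For a family $x$ and $k=0,1,2,\dots$ put
$$
\sigma_k^u(x)=\min\big\{[x-y]_{\infty,u}:\ y\in V_S,\ |S|\le k\big\}.
$$
For a single vector we omit $u$. Put also $\alpha_j^u(x)=\sigma^u_{2^j}(x)$ for $j\ge0$, and $\alpha^u_{-1}(x)=\sigma_0^u(x)$. Since $\sigma_k^u(x)$ is nonincreasing in $k$,
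\begin{equation}\label{dyadic}
\sum_{j=0}^l2^j\alpha^u_{j-1}(x)\le4\sum_{k<2^l}\sigma_k^u(x),\qquad l\ge0.
\end{equation}
The next lemma is the usual Jackson--Bernstein argument (cf. \cite[Chapter 7]{BL}).

\begin{lemma}\label{approx}
$[x]_{r,u}\asymp\big(\sum_{k\ge0}\sigma_k^u(x)^r\big)^{1/r}$, with constants depending only on $r$.
\end{lemma}

\begin{proof}
Let $k\ge1$ and $x=\sum_ha_h+b$ with $a_h\in F_h$. Take $S$ from Lemma \ref{cut}(b) for the weight $w(h)=\|a_h\|_u$. Applying Lemma \ref{proj}(b) with $y=\sum_{h\notin C}a_h$, we get
$$
\sigma_{2k}^u(x)\le[R_Sx]_{\infty,u}\le9\Big(\frac1k\sum_h\|a_h\|_u+[b]_{\infty,u}\Big).
$$
Thus $\sigma_{2k}^u(x)\le9K_u(k,x)/k$. Moreover, $\sigma_0^u(x)=K_u(1,x)$, and $K_u(t,x)/t$ is nonincreasing. This proves the lower estimate for $[x]_{r,u}$.

For the upper estimate, let $y_j$ attain the minimum defining $\alpha_j^u(x)$; in particular, $y_{-1}=0$. By Lemmas \ref{cut}(a) and \ref{proj}(c),
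$$
[y_j-y_{j-1}]_{1,u}\le88\cdot2^j\alpha^u_{j-1}(x).
$$
Hence, by \eqref{dyadic},
$$
K_u(2^l,x)\le[y_l]_{1,u}+2^l\alpha_l^u(x)\lesssim\sum_{k<2^l}\sigma_k^u(x).
$$
Since $K_u(t,x)=t\sigma_0^u(x)$ for $t\le1$, we obtain $K_u(t,x)\lesssim\int_0^t\sigma^u_{\lfloor\tau\rfloor}(x)\,d\tau$ for all $t>0$. It remains to apply Hardy's inequality in $L^r$.
\end{proof}

The following substitute for Minkowski's inequality is the key step.

\begin{lemma}\label{mink}
For all finite families $\xi$ and $\eta$ in $V$,
$$
[\xi]_{r,p}\lesssim\Big(\sum_i[\xi_i]_r^p\Big)^{1/p}\qquad\text{and}\qquad\Big(\sum_i[\eta_i]_r^q\Big)^{1/q}\lesssim[\eta]_{r,q}.
$$
\end{lemma}

\begin{proof}
Fix $l\ge0$ and write $\alpha_{ij}=\alpha_j(\xi_i)$. For $0\le j\le l$ choose sets $S_{ij}$ with $|S_{ij}|\le2^j$ and vectors $y_{ij}\in V_{S_{ij}}$ such that $[\xi_i-y_{ij}]_\infty=\alpha_{ij}$. Put $y_{i,-1}=0$. Define
$$
w=\sum_i\sum_{j=0}^l\alpha_{i,j-1}^p\,\chi_{S_{ij}},\qquad B=\sum_i\sum_{j=0}^l2^j\alpha_{i,j-1}^p .
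$$
Then $w(T)\le B$. By Lemma \ref{cut}(b), there is an admissible set $S$ with $|S|\le2^{l+1}$ such that $w(C)\le2^{-l}B$ for all components $C$ of $T\setminus S$.

Let $g\in C$, and fix $i$. If $j$ is the least index for which $S_{ij}$ meets $C$, then $y_{i,j-1}\in V_{T\setminus C}$, and Lemma \ref{proj}(b) gives $\|\pi_gR_S\xi_i\|\le9\alpha_{i,j-1}$. If there is no such index, then likewise $\|\pi_gR_S\xi_i\|\le9\alpha_{il}$. Summing over $i$, we get
$$
\|\pi_gR_S\xi\|_p^p\le9^p\Big(w(C)+\sum_i\alpha_{il}^p\Big)\le2\cdot9^p\,2^{-l}B .
$$
So the same bound holds for $\sigma^p_{2^{l+1}}(\xi)^p$.

Put $\beta_k=\sum_i\sigma_k(\xi_i)^p$. As in \eqref{dyadic}, we have $B\le4\sum_{k<2^l}\beta_k$. Also $\sigma_0^p(\xi)^p\le\beta_0$. Therefore
$$
\sigma_k^p(\xi)^p\lesssim\frac1{k+1}\sum_{j=0}^k\beta_j,\qquad k\ge0 .
$$
Since $r/p>1$, Hardy's inequality, the triangle inequality in $\ell^{r/p}$ and Lemma \ref{approx} yield
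$$
[\xi]_{r,p}^p\lesssim\|(\beta_k)\|_{r/p}\le\sum_i\Big(\sum_k\sigma_k(\xi_i)^r\Big)^{p/r}\lesssim\sum_i[\xi_i]_r^p .
$$
This is the first inequality.

We obtain the second one by duality. Let $T^*$ be the network on the same forest with the spaces $F_g^*$, in which the roles of $v_{gh}$ and $\psi_{gh}$ are interchanged. It is separated, and its operators $t_\gamma$ are the adjoints of the operators of the reversed walks in $T$. Hence, for $x=\sum_hx_h\in V(T)$ and $f=\sum_gf_g\in V(T^*)$, the formula
$$
\langle x,f\rangle=\sum_gf_g(\pi_gx)=\sum_h(\pi_hf)(x_h)
$$
defines a pairing. It is nondegenerate, because the maps $\pi_g$ separate points in both spaces. We extend it to families by summation.

The unit ball of $[\cdot]_{1,u}$ is the convex hull of the unit balls of the spaces $\ell^u(F_h)$. So the norm dual to $[\cdot]_{1,u}$ is $[\cdot]_{\infty,u'}$. Interchanging $T$ and $T^*$, we see that the norm dual to $[\cdot]_{\infty,u}$ is $[\cdot]_{1,u'}$. Now $[\cdot]_{r,u}$ is the norm of the real interpolation space with parameters $(1-1/r,r)$. By the duality theorem \cite[Theorem 3.7.1]{BL}, its dual norm is equivalent to $[\cdot]_{r',u'}$, with constants depending only on $r$. Since $q'<r'$, the first inequality, applied in $T^*$, gives
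$$
[f]_{r',q'}\lesssim\Big(\sum_i[f_i]_{r'}^{q'}\Big)^{1/q'}.
$$
Passing to the dual norms, we get the second inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{forest}]
Assume that $c=\max_g\cI(F_g)$ is finite. Let $x_j\in V$, and let $\xi$ and $\eta$ be as in \eqref{xieta}. Given $k\ge0$, Lemma \ref{cut}(a) provides an admissible set $S$ with $|S|\le2k$ and a family $y\in V_S$ with $[\xi-y]_{\infty,p}=\sigma_k^p(\xi)$. By Lemma \ref{proj}, $[R_S\xi]_{\infty,p}\le9\sigma_k^p(\xi)$. Applying $\mathcal I$ to the vectors $\pi_gR_Sx_j\in F_g$ for each $g$, we find that
$$
\sigma_{2k}^q(\eta)\le[R_S\eta]_{\infty,q}\le c\,[R_S\xi]_{\infty,p}\le9c\,\sigma_k^p(\xi).
$$
Thus $[\eta]_{r,q}\lesssim c\,[\xi]_{r,p}$ by Lemma \ref{approx}, and Lemma \ref{mink} completes the proof.
\end{proof}

\section{Layered networks of large girth.}\label{girth}

Here we prove Proposition \ref{finite}. We first show that any small part of a network of large girth is contained in a complemented forest.

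\begin{lemma}\label{retract}
Let $L,\nu\ge1$ be integers, and let $\Gamma$ be a network of range $L$ and girth greater than $2L\nu$. Then every set of at most $\nu$ nodes is contained in an induced forest $T\subset\Gamma$ with the following property. The natural map $\iota\colon V(T)\to V(\Gamma)$ has a left inverse $\rho$, and both $\iota$ and $\rho$ are contractions for $[\cdot]_1$ and $[\cdot]_\infty$, and hence for $[\cdot]_r$.
\end{lemma}

\begin{proof}
Start with the subgraph $T$ induced by the given set, which we may assume to be nonempty. Suppose that some walk of length between $2$ and $2L$ has both ends in $T$ and all interior nodes outside $T$. Then add these interior nodes to $T$, and repeat. During the first $\nu$ steps $T$ has at most $2L\nu$ nodes, so it remains a forest. Hence each step joins two different components of $T$, and the process stops after fewer than $\nu$ steps. We arrive at an induced forest $T$ such that
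\begin{equation}\label{closed}
\text{every walk of length at most $2L$ with both ends in $T$ stays in $T$.}
\end{equation}

For a node $h\notin T$, at most one walk of length at most $L$ starts at $h$ and ends at its first visit to $T$. Indeed, from two such walks we would obtain, after removing their common initial part, a walk violating \eqref{closed}. We denote this walk by $\gamma(h)$, if it exists.

Let $y\in F_h$. Put $\rho y=y$ if $h\in T$. If $h\notin T$, put $\rho y=t_{\gamma(h)}y$, or $\rho y=0$ when $\gamma(h)$ does not exist. By \eqref{closed}, a walk of length at most $L$ that ends in $T$ stays in $T$ after its first visit there. Therefore
$$
\pi_g^T\rho y=\pi_g^\Gamma y,\qquad g\in T .
$$
The maps $\pi_g^T$ separate points, so $\rho$ is well defined on $V(\Gamma)$. It is clear now that $\rho\iota$ is the identity, that $\rho$ is a contraction for both seminorms, and that $\iota$ is a contraction for $[\cdot]_1$.

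Finally, let $x\in V(T)$. For $g\in T$ we have $\pi_g^\Gamma\iota x=\pi_g^Tx$. For $g\notin T$, every walk of length at most $L$ from $T$ to $g$ consists of a walk in $T$ followed by the reverse $\gamma^-$ of $\gamma(g)$. So $\pi_g^\Gamma\iota x$ equals either $0$ or $t_{\gamma^-}\pi_h^Tx$, where $h$ is the last node of $\gamma(g)$. Thus $[\iota x]_\infty\le[x]_\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
{\it Step 1: the space at a node.}
Let $a_1,\dots,a_m$ be a $1/k$-net of the unit sphere of $G$; note that $m\ge2$. Choose $f_i\in G^*$ with $\|f_i\|=f_i(a_i)=1$. Consider $\R^{3m}$ with its usual inner product and the unit vector basis
$$
e_1,\dots,e_m,\ e'_1,\dots,e'_{2m},
$$
and put $e'_{2m+1}=e'_1$. We call these $3m$ vectors {\it inputs}. The map $Ja=\sum_if_i(a)e_i$ satisfies $\|a\|/2\le\|Ja\|_\infty\le\|a\|$. Put
$$
b_{2i-1}=Ja_i,\qquad b_{2i}=2e_i-Ja_i,\qquad i=1,\dots,m .
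$$
Both vectors have sup-norm $1$, and their coordinate at $e_i$ equals $1$. The {\it outputs} are the $8m$ vectors
$$
o=b_j\pm e'_j\pm e'_{j+1},\qquad j=1,\dots,2m .
$$
Such an output is {\it attached} to the three inputs $e_{\lceil j/2\rceil}$, $e'_j$ and $e'_{j+1}$; we then write $o\sim e$. This relation makes the $11m$ inputs and outputs into a connected graph. Each input $e$ is attached to eight outputs, $\langle o,e\rangle=\pm1$ for $o\sim e$, and
\begin{equation}\label{mean}
e=\frac18\sum_{o\sim e}\langle o,e\rangle\,o .
\end{equation}

Write $y\in\R^{3m}$ as $y=Ja+h$ with $h\perp J(G)$, and put $|y|=\|a\|+\|h\|_2$. Then $\|y\|_\infty\le|y|\le3\|y\|_2$. Let $F$ be the space $\R^{3m}$ with the norm
$$
\|y\|_F=\max\big(\|y\|_\infty,\ |y|/9\big).
$$
Every output has the form $\pm Ja_i+z$ with $\|z\|_2\le\sqrt6$, and $1+3\sqrt6<9$. Hence all inputs and outputs have norm $1$ in $F$. Moreover, $F$ is $9$-isomorphic to the $\ell^1$-sum of $G$ and a Hilbert space, so that
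\begin{equation}\label{FG}
\cI(F)\le18\,\cI(G).
\end{equation}

To inputs and outputs we assign the functionals
$$
\psi^e(y)=\langle y,e\rangle,\qquad\psi^o(y)=\frac13\sum_{e\sim o}\langle o,e\rangle\langle y,e\rangle .
$$
They have norm $1$ on $F$, and $\psi^e(e)=\psi^o(o)=1$. For inputs $e\ne\tilde e$ and outputs $o\ne\tilde o$ we have
\begin{equation}\label{values}
\psi^e(\tilde e)=0,\qquad|\psi^o(e)|\le1/3,\qquad|\psi^o(\tilde o)|\le2/3 .
\end{equation}
To see the last inequality, note that if $o$ and $\tilde o$ have different indices $j$, then one of the three terms of $\psi^o(\tilde o)$ vanishes. If they have the same index, then $|\psi^o(\tilde o)|=1/3$.

\smallskip
{\it Step 2: the space $W$.}
Put
$$
n=m^3k^2,\qquad\delta=(3m)^{-n},\qquad D=r'(11m)^{2n+2}.
$$
Define $\tau>0$ by $D\tau^{1-s/r}\delta^{-s/r}=1$, and let $\nu=\lceil(\delta\tau)^{-s}\rceil$.

We need a finite graph $\Gamma$ of girth greater than $4n\nu$ whose nodes are divided into layers $1,\dots,n$, with edges only between consecutive layers. Each node of a layer $t<n$ must have exactly $8m$ neighbours in layer $t+1$, and each node of a layer $t>1$ must have exactly $3m$ neighbours in layer $t-1$.

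The degree conditions are met by the following graph. Its $t$-th layer is $\{1,\dots,8m\}^{t-1}\times\{1,\dots,3m\}^{n-t}$, and two words from layers $t$ and $t+1$ are adjacent when they agree outside the $t$-th position. To increase the girth, we pass to covering graphs, which preserves the layers and degrees. Given a graph with edge set $\mathcal E$, take as new nodes the pairs $(g,c)$ with $c\in\mathbb Z_2^{\mathcal E}$, and join $(g,c)$ to $(h,c+\chi_{\{f\}})$ for each edge $f=\{g,h\}$. A cycle in this cover projects to a closed walk that uses every edge an even number of times. So the girth at least doubles, and finitely many repetitions produce $\Gamma$.

We place a copy $F_g$ of $F$ at every node $g$. We assign the outputs of $F_g$ bijectively to the edges going up from $g$, and the inputs to the edges going down, whenever such edges exist. Together with the functionals from Step 1, this makes $\Gamma$ a network, which is separated by \eqref{values}. A walk of length greater than $2n$ contains a step up followed by a step down. At the node between these steps it enters through one input and leaves through another, so $t_\gamma=0$ by \eqref{values}. Thus $\Gamma$ has range $L=2n$.

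Let $Z$ be the family of all inputs of the nodes of the first layer. Each $F_g$ is spanned by its inputs, and the inputs of layer $t+1$ are the outputs of layer $t$. Hence $Z$ spans $V(\Gamma)$. The number of defining relations of $V(\Gamma)$ is $3m$ times the number of nodes outside the first layer, so $\dim V(\Gamma)\ge|Z|$. Therefore $Z$ is a basis.

We write $x(z)$, $z\in Z$, for the coordinates of $x\in V(\Gamma)$, and $\|x\|_{\ell^u}$ for their $\ell^u$-norm. Let $W$ be the space $V(\Gamma)$ with the norm
$$
\|x\|_W=[x]_r+\delta\|x\|_{\ell^s}.
$$
By induction on the layer, $\|v\|_{\ell^1}\le(3m)^n$ for every input or output $v$ of every node. So, by \eqref{node}, all these vectors satisfy
\begin{equation}\label{ports}
(r')^{1/r}\le\|v\|_W\le2(r')^{1/r}.
\end{equation}
Next, $[x]_1\le\|x\|_{\ell^1}$. Also $[x]_\infty\le(11m)^{2n+2}\|x\|_{\ell^\infty}$, since at most $(11m)^{2n+1}$ nodes lie within distance $2n$ of a given node. The $K$-functional of the couple $(\ell^1,\ell^\infty)$ is the integral of the nonincreasing rearrangement, so Hardy's inequality gives
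\begin{equation}\label{D}
[x]_r\le D\|x\|_{\ell^r}.
\end{equation}
It is essential that $D$ does not depend on the girth.

\smallskip
{\it Step 3: proof of {\rm (a)}.}
We may multiply $N$ by a positive constant, since this only rescales $A$. By \eqref{ports}, we can thus assume that $1\le N(v)\le2\Lambda$ for all inputs and outputs $v$. For a node $g$ put
$$
\Delta(g)=\frac1{8m}\sum_oN(o)^2-\frac1{3m}\sum_eN(e)^2,
$$
where $o$ and $e$ run over the outputs and inputs of $F_g$. The outputs of layer $t$ are identified bijectively with the inputs of layer $t+1$. Hence the sum over $t$ of the averages of $\Delta$ on layer $t$ telescopes, and it does not exceed $4\Lambda^2$. So there is a node $g$ with $\Delta(g)\le4\Lambda^2/n$. From now on we work in $F_g$.

By \eqref{mean}, $\sum_{o\sim e}(N(o)-N(e))\ge0$ for each input $e$. Therefore
\begin{align*}
24m\,\Delta(g)&=\sum_e\sum_{o\sim e}\big(N(o)^2-N(e)^2\big)\\
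&=\sum_e\sum_{o\sim e}\Big(\big(N(o)-N(e)\big)^2+2N(e)\big(N(o)-N(e)\big)\Big)\\
&\ge\sum_e\sum_{o\sim e}\big(N(o)-N(e)\big)^2 .
\end{align*}
Thus $|N(o)-N(e)|\le10\Lambda/(mk)$ whenever $o\sim e$. By connectedness, the values of $N$ at all inputs and outputs lie within $\theta=110\Lambda/k$ of the number $\lambda=N(e_1)\ge1$.

Each $b_j$ is an average of four outputs, so $N(b_j)\le\lambda+\theta$. Consequently,
$$
\lambda+\theta\ge N(Ja_i)\ge2N(e_i)-N(b_{2i})\ge\lambda-3\theta,\qquad i=1,\dots,m .
$$
Let $\mu$ be the maximum of $N(Ja)$ on the unit sphere of $G$. Then $\mu\le\lambda+\theta+\mu/k$, whence $\mu\le2(\lambda+\theta)$. For every unit vector $a\in G$ we get
$$
|N(Ja)-\lambda|\le3\theta+\mu/k\le700\Lambda\lambda/k .
$$
So the map $A=\lambda^{-1}J\colon G\to F_g\subset W$ has the required property.

\smallskip
{\it Step 4: proof of {\rm (b)}.}
The cases $\cI(G)=0$ and $\cI(G)=\infty$ are trivial, so after scaling we may assume that $\cI(G)=1$. Let $x_j\in W$, let $\xi$ and $\eta$ be as in \eqref{xieta}, and suppose that $\sum_i\|\xi_i\|_W^p\le1$. Put
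$$
\varphi(z)=\Big(\sum_i|\xi_i(z)|^p\Big)^{1/p},\qquad z\in Z .
$$
Since $p\le s$, Minkowski's inequality gives $\|\varphi\|_{\ell^s}\le1/\delta$. Since $\cI(\R)\le1$, we have $(\sum_i|\eta_i(z)|^q)^{1/q}\le\varphi(z)$ for each $z$. As $s<q$, it follows that
\begin{equation}\label{spart}
\delta\Big(\sum_i\|\eta_i\|_{\ell^s}^q\Big)^{1/q}\le\delta\|\varphi\|_{\ell^s}\le1 .
\end{equation}

The set $Z_0=\{z:\varphi(z)>\tau\}$ has at most $\nu$ elements. Write $\eta_i=\eta_i'+\eta_i''$, where $\eta'_i$ is supported on $Z_0$ and $\eta''_i$ on $Z\setminus Z_0$. By \eqref{D} and Minkowski's inequality,
$$
\Big(\sum_i[\eta''_i]_r^q\Big)^{1/q}\le D\|\varphi\chi_{Z\setminus Z_0}\|_{\ell^r}\le D\tau^{1-s/r}\delta^{-s/r}=1 .
$$
Apply Lemma \ref{retract} to the set of nodes carrying the elements of $Z_0$. Then $\iota\rho\eta'_i=\eta'_i$, and so
$$
\eta_i=\iota\rho\eta_i+(\eta''_i-\iota\rho\eta''_i).
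$$
We now use Proposition \ref{forest} for the vectors $\rho x_j\in V(T)$, together with \eqref{FG}. This gives
$$
\Big(\sum_i[\eta_i]_r^q\Big)^{1/q}\le\Big(\sum_i[\rho\eta_i]_r^q\Big)^{1/q}+2\le M_1\Big(\sum_i[\rho\xi_i]_r^p\Big)^{1/p}+2\le M_1+2,
$$
where $M_1$ depends only on $p$, $q$ and $r$. In view of \eqref{spart}, assertion (b) holds with $M_0=M_1+3$.
\end{proof}

\section{Spaces forced by Banach lattices and symmetric sequence spaces.}

For lattices, unlike general spaces of given type and cotype, renorming does improve the local geometry. The second main result says that Theorem \ref{renorm}(b) accounts for all of the possible improvement.

\begin{theor}\label{sym}
Let $1\le p\le q<\infty$. There is a separable symmetric sequence space $U\in\cL(p,q)$ such that, for every Banach space $E$, the following conditions are equivalent:

{\rm (i)} $E$ is forced by $U$;

{\rm (ii)} $E$ is forced by some $p$-convex and $q$-concave Banach lattice;

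{\rm (iii)} $E$ is finitely represented in some lattice from $\cL(p,q)$.

In particular, $U$ is finitely represented in every Banach space isomorphic to $U$.
\end{theor}

Let $G$ be the space $\R^d$ with a lattice norm. Put $G^{(1)}=G$, and let $G^{(n+1)}$ be the space of $d$-tuples $(y_i)$ of elements of $G^{(n)}$ with the norm $\|(\|y_i\|)_{i=1}^d\|_G$. We identify $G^{(n)}$ with the $n$-th tensor power of $\R^d$, so that
$$
\|a_1\otimes\dots\otimes a_n\|=\|a_1\|\cdots\|a_n\| .
$$
If $G\in\cL(p,q)$, then it follows directly from the definitions that $\ell^p_M(G^{(n)})\in\cL(p,q)$ for all $M$ and $n$. The next proof uses concentration of measure, as does Milman's proof of Dvoretzky's theorem (see \cite{MS}).

\begin{prop}\label{tensor}
Let $G$ be as above, $1\le p<\infty$, $\Lambda\ge1$ and $\varepsilon>0$. There are $M$ and $n$ with the following property. For every norm $N$ on $\ell^p_M(G^{(n)})$ with $\|x\|\le N(x)\le\Lambda\|x\|$, there are a linear isometric embedding $A\colon G\to\ell^p_M(G^{(n)})$ and a number $\lambda\in[1,\Lambda]$ such that $|N(Aa)-\lambda|\le\varepsilon$ whenever $\|a\|=1$.
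\end{prop}

\begin{proof}
Let $\delta=\varepsilon/(1+\Lambda)$, and let $\mathcal N$ be a $\delta$-net of the unit sphere of $G$ with $m$ elements. For a word $w\in\mathcal N^n$ put $\widehat w=w_1\otimes\dots\otimes w_n$. For an $M$-tuple of words put
$$
\Phi(w^1,\dots,w^M)=N\big(M^{-1/p}(\widehat{w^1},\dots,\widehat{w^M})\big)\in[1,\Lambda].
$$
If two tuples differ in $\theta M$ words, then their values of $\Phi$ differ by at most $2\Lambda\theta^{1/p}$.

Let $\lambda$ be a median of $\Phi$ under the uniform distribution. The normalized Hamming distance to a set of probability at least $1/2$ has variance at most $1/M$, by the Efron--Stein inequality. Since it vanishes with probability at least $1/2$, its mean is at most $(2/M)^{1/2}$. Applying this to the sets $\{\Phi\le\lambda\}$ and $\{\Phi\ge\lambda\}$, we obtain
$$
\mathbb E|\Phi-\lambda|\le4\Lambda(2/M)^{1/(2p)}.
$$

Now choose a word $w\in\mathcal N^n$ and a position $j\in\{1,\dots,n\}$ uniformly and independently. The formula
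$$
Ba=w_1\otimes\dots\otimes w_{j-1}\otimes a\otimes w_{j+1}\otimes\dots\otimes w_n
$$
defines a random linear isometric embedding of $G$ into $G^{(n)}$. Let $B_1,\dots,B_M$ be independent copies of $B$, and put $Aa=M^{-1/p}(B_1a,\dots,B_Ma)$.

Fix $a\in\mathcal N$, and consider the word obtained from $w$ by writing $a$ in position $j$. Its law has the density
$$
v\mapsto\frac mn\,\big|\{i:\ v_i=a\}\big|
$$
with respect to the uniform distribution on $\mathcal N^n$. This density has mean $1$ and variance at most $m/n$. Hence the word can be coupled with a uniform word so that the two differ with probability at most $(m/n)^{1/2}$. Using this coupling independently in the $M$ coordinates, we get
$$
\mathbb E|N(Aa)-\lambda|\le4\Lambda(2/M)^{1/(2p)}+2\Lambda(m/n)^{1/(2p)}.
$$
Choose $M$ and $n$ so that the right-hand side is less than $\delta/m$; this choice does not depend on $N$. Then some realization of $A$ satisfies $|N(Aa)-\lambda|<\delta$ for all $a\in\mathcal N$. On the whole unit sphere it satisfies $|N(Aa)-\lambda|\le\delta+\Lambda\delta=\varepsilon$.
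\end{proof}

\begin{proof}[Proof of Theorem \ref{sym}]
We first construct a separable symmetric sequence space $U\in\cL(p,q)$ that contains uniformly isomorphic copies of all finite-dimensional lattices from $\cL(p,q)$. If $p=q$, these lattices are the spaces $\ell^p_d$, and we take $U=\ell^p$. For $p<q$ we use a version of the construction of Davis (see \cite[\S\,3.b]{LT1}).

Choose a sequence of finite-dimensional lattices from $\cL(p,q)$ that is dense among all such lattices for the Banach--Mazur distance. Let $Y\in\cL(p,q)$ be their $\ell^p$-sum, viewed as a sequence lattice with normalized unit vectors. Put $\gamma=(1/p-1/q)/2$ and $\kappa=(1/p+1/q)/2$. Choose positive integers $k_1<k_2<\dots$ such that
\begin{equation}\label{lac}
\sum_{i\ne j}\min(k_i/k_j,\,k_j/k_i)^\gamma\le1 .
\end{equation}
For $x\in c_{00}$ define
$$
\|x\|_{(j)}=\inf_{x=y+z}\big(k_j^{-\gamma}\|y\|_p+k_j^\gamma\|z\|_q\big),\qquad\|x\|_U=\big\|\big(\|x\|_{(j)}\big)_{j=1}^\infty\big\|_Y .
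$$
The last norm is finite, since $\sum_jk_j^{-\gamma}<\infty$, and it is symmetric. Let $U$ be the completion of $c_{00}$ in this norm.

The norm dual to $\|\cdot\|_{(j)}$ is $\max(k_j^\gamma\|\cdot\|_{p'},\,k_j^{-\gamma}\|\cdot\|_{q'})$. It is $q'$-convex and $p'$-concave with constants at most $2$. By duality \cite[Proposition 1.d.4]{LT2}, $\|\cdot\|_{(j)}$ is $p$-convex and $q$-concave with constants at most $2$. Hence the same is true of $U$.

If a set $S$ has $k$ elements, then H\"older's inequality shows that
$$
\|\chi_S\|_{(j)}=\min\big(k_j^{-\gamma}k^{1/p},\,k_j^\gamma k^{1/q}\big)=k^\kappa\min(k/k_j,\,k_j/k)^\gamma .
$$
Take disjoint sets $S_i$ with $|S_i|=k_i$, and put $u_i=k_i^{-\kappa}\chi_{S_i}$. For $a\in c_{00}$ we have
$$
|a_j|\le\Big\|\sum_ia_iu_i\Big\|_{(j)}\le|a_j|+\|a\|_\infty\sum_{i\ne j}\min(k_i/k_j,\,k_j/k_i)^\gamma .
$$
By \eqref{lac}, this gives $\|a\|_Y\le\|\sum_ia_iu_i\|_U\le2\|a\|_Y$. Thus $U$ contains an isomorphic copy of $Y$. Finally, we renorm $U$ according to Theorem \ref{renorm}(b). It remains symmetric and now belongs to $\cL(p,q)$.

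The implication (i)$\Rightarrow$(ii) is trivial, and (ii)$\Rightarrow$(iii) follows from Theorem \ref{renorm}(b). To prove (iii)$\Rightarrow$(i), it suffices to show that $U$ forces each finite-dimensional lattice $G\in\cL(p,q)$. A space isomorphic to $U$ contains $\Lambda$-isomorphic copies of all the spaces $\ell^p_M(G^{(n)})$, with $\Lambda$ independent of $M$ and $n$. By Proposition \ref{tensor}, it contains almost isometric copies of $G$.
\end{proof}

\begin{remark}
Two questions remain open. We do not know whether the space $X$ in Corollary \ref{cor type} can be chosen so that it also forces itself, as $U$ does. Nor do we know a description of the finite-dimensional norms forced by superreflexive spaces. Theorem \ref{renorm}(a) gives a necessary condition for this, and Theorem \ref{sym} with $p>1$ gives a sufficient one.
\end{remark}

\end{document}
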